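\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\mh}{\mathfrak{h}}
\newcommand{\ml}{\mathfrak{l}}
\newcommand{\mz}{\mathfrak{z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{\overline{G}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\braket}[1]{\langle #1\rangle}
\newcommand{\thm}[1]{Theorem~\ref{#1}}
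\newcommand{\lem}[1]{Lemma~\ref{#1}}
\newcommand{\cor}[1]{Corollary~\ref{#1}}
\newcommand{\sect}[1]{Section~\ref{#1}}

\begin{document}
\title{Uniform spectral gap and expansion of\\ Jones braid representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Jones representations of the braid group $B_n$ at $t=\exp(2\pi i/r)$ are
known to be dense when $r=5$ or $r\ge 7$. We show that the denseness is uniform
in the number of strands: the Laplacian of the Artin generators has a spectral
gap, on all representations of the projective closure at once, that does not
depend on $n$. This is optimal up to a constant. We deduce that a bounded
number of braids make these compact groups, whose rank is exponential in $n$,
into a family of expanders. We also deduce that random braids of depth $O(nk)$
are unitary $k$-designs, that their complexity grows linearly for an
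exponentially long time, and a limit law for the Jones polynomial of random
links with barely more than $n^2$ crossings. The main step is a gluing theorem
for Haar measures that holds in every unitary fusion category.
\end{abstract}

\section{Introduction}

This article concerns the unitary representations of the braid group $B_n$ that
underlie the Jones polynomial $J(L,t)$ at a principal root of unity
$t=\exp(2\pi i/r)$. In all statements about braids, $r=5$ or $r\ge 7$, and
$n\ge 5$ unless we say otherwise. There is one representation
$X(n,c)=X(n\cdot 1,c,t)$ for each color $c$ at infinity. Freedman, Larsen, and
Wang \cite{FLW} proved that the image of $B_n$ is dense in
$$\bG_n=\prod_c \PSU(X(n,c)),$$
which is the reason that braiding is universal for quantum computation.
Kuperberg \cite{Kup} gave a second proof and extended the result, in the
Zariski topology, to other values of $t$. We ask how quickly braids fill out
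$\bG_n$.

When $n$ is fixed there are good answers. The Solovay--Kitaev algorithm
\cite{KupSK} finds short approximating braids, and a theorem of Bourgain and
Gamburd \cite{BG1,BG2} gives a spectral gap on each factor of $\bG_n$. The
constants in these results depend on the group, whose dimension is exponential
in $n$. But $n$ is the size of the quantum computer, or twice the number of
bridges of a link, and it is the parameter that grows in applications. We
control this dependence. Let $\tau_1,\dots,\tau_{n-1}$ be the Artin generators.

\begin{theorem}
There is a constant $\gamma=\gamma(r)>0$ with the following property. For every
$n$, every unitary representation of $\bG_n$ without non-zero invariant
vectors, and every vector $v$ in it,
$$\sum_{i=1}^{n-1}\norm{\tau_i v-v}^2\ge\gamma\norm{v}^2.$$
\label{th:gap}
\end{theorem}

No bound that grows with $n$ is possible. In the adjoint representation of a
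factor, the traceless part of $\tau_1$ is fixed by every generator other than
$\tau_2$, so for this vector the sum is at most $4\norm{v}^2$. Thus the lazy
random walk on the Artin generators has spectral gap $\Theta(1/n)$ on
$L^2(\bG_n)$. With other generators, the gap of the walk is constant.

\begin{theorem}
There are generating sets $\Sigma_n\subset B_n$, whose size is bounded by an
absolute constant and which do not depend on $r$, such that
$$\max_{b\in\Sigma_n}\norm{bv-v}\ge\gamma'\norm{v}$$
for all $n$ and all $v$ as in \thm{th:gap}, where $\gamma'=\gamma'(r)>0$.
\label{th:expander}
\end{theorem}

In other words, the Jones representations make the groups $\bG_n$, and their
simple factors, into expanders of bounded degree and unbounded rank.

Define a \emph{sweep} to be the random braid
$(\tau_1^{e_1}\tau_3^{e_3}\cdots)(\tau_2^{e_2}\tau_4^{e_4}\cdots)$, where the
exponents are independent and equal $-1,0,1$ with probabilities
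$\frac14,\frac12,\frac14$. Let $\beta_m$ be a product of $m$ independent
sweeps. It has depth $2m$ and fewer than $nm$ crossings.

\begin{corollary}
There are constants $\eta,C>0$, depending only on $r$, such that:
\begin{enumerate}
\item For every unitary representation $\pi$ of $\bG_n$,
$$\Bigl\lVert\E\,\pi(\beta_m)-\int_{\bG_n}\pi(g)\,dg\Bigr\rVert\le e^{-\eta m}.$$
\item For all $k\ge1$ and $0<\eps<1$, the action of $\beta_m$ on $X(n,c)$ is a
unitary $k$-design with relative error $\eps$ once
$m\ge C(nk+\log(1/\eps))$.
\item If $0<\eps\le\frac12$, then every element of $\bG_n$ is within $\eps$ of
a braid with at most $CnD_n\log(1/\eps)$ crossings, where
$D_n=\sum_c(\dim X(n,c))^2$.
\item If $m\le\frac13\dim X(n,c)$, then with probability at least
$1-Ce^{-m/C}$, every braid whose action on $X(n,c)$ is within $\frac12$ of that
of $\beta_m$ has at least $m/(C\log n)$ crossings.
\item Let $n$ be even and let $L$ be the plat closure of $\beta_m$. If
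$n\to\infty$ and $m/n\to\infty$, then $|J(L,t)|^2$ converges in distribution to
the exponential law with mean $r/(4\sin^2(2\pi/r))$.
\end{enumerate}
\label{c:random}
\end{corollary}

Case 3 is an effective form of the denseness theorem. Its bound is the
dimension of the group times the number of digits, apart from the factor
$n=O(\log D_n)$; it asserts existence and does not give an algorithm. Freedman,
Larsen, and Wang \cite{FLW} derived a Gaussian law for values of the Jones
polynomial by sending the length of the braid to infinity before the number of
strands. In case 5, barely more than $n^2$ crossings are enough.

All of these results come from a theorem that does not mention braids. Let $Z$
be an object of a unitary fusion category. For $0\le a\le b\le n$, let $G[a,b]$
be the group of special unitary endomorphisms of the factors $a+1,\dots,b$ of
$Z^{\otimes n}$, and let $P[a,b]$ be the operator that averages over this
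group. (See \sect{s:defs}.)

\begin{theorem}
Suppose that $Z$ has dimension greater than $1$. There are constants $C$,
$\ell_0$, and $\theta<1$, depending only on $Z$, such that the following hold
for all $n$, in every unitary representation of $G[0,n]$.
\begin{enumerate}
\item If $0\le a\le b\le n$, then
$\norm{P[a,n]\,P[0,b]-P[0,n]}\le C\theta^{\,b-a}$.
\item If $\ell_0\le\ell\le n$, then
$\sum_{a=0}^{n-\ell}(1-P[a,a+\ell])\ge\frac12(1-P[0,n])$.
\end{enumerate}
\label{th:glue}
\end{theorem}

\thm{th:glue} covers every anyon chain, as well as circuits of qudits with or
without a finite symmetry group. The closest earlier work is on ordinary
circuits. Brand\~ao, Harrow, and Horodecki \cite{BHH} proved a gap for the
$k$th moment that decays polynomially in $k$, and Haferkamp \cite{Haf} improved
the exponent. Chen, Haah, Haferkamp, Liu, Metger, and Tan \cite{CHH} obtained a
gap that is inverse polynomial in $n$ for moments up to exponential order.
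Recently Baer and Haah \cite{BH} obtained a constant gap, so that for qubits
\thm{th:glue} amounts to another proof of their result. Schuster, Haferkamp,
and Huang \cite{SHH} proved a gluing lemma for qubits whose error depends on
the moment. For the Jones representations, we know of no earlier gap that holds
in all representations and is even inverse polynomial in $n$.

Two things separate our setting from that of qubits. The space $X(n,c)$ is not
a tensor product, since its dimension grows like a power of the irrational
number $2\cos(\pi/r)$. Moreover, although $X(n,c)$ has a basis of paths of
colors, a local braid cannot read those colors, because each of them is the
total charge of all of the strands to one side.

As in \cite{BHH}, we use Nachtergaele's martingale method \cite{Nac} and
Oliveira's contraction argument \cite{Oli}. The main new tool is
\lem{l:insert}, which turns a weak spectral gap into a nearly exact identity by
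counting weights. The other new step, in \sect{s:mproofs}, dispenses with
reading the colors. Following the plan of \cite{Kup}, we state the tools in
\sect{s:tools} and prove them in \sect{s:toproofs}. \sect{s:quantum} has the
facts that we need about fusion categories. Theorems~\ref{th:glue} and
\ref{th:gap} are proved in \sect{s:mproofs}, and \cor{c:random} and
\thm{th:expander} in \sect{s:other}. We have not tried to estimate the
constants.

\section{Definitions for the main results}
\label{s:defs}

\subsection{Analysis}

A representation of a compact group $G$ will always be continuous and unitary,
on a Hilbert space of any dimension. If $H\subseteq G$ is a closed subgroup,
then $P_H=\int_H h\,dh$ is the orthogonal projection onto the $H$-invariant
vectors. We often use the fact that if $K$ normalizes $H$, then $P_H$ sends
$K$-invariant vectors to $K$-invariant vectors. For closed subgroups
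$H,K\subseteq G$, let
$$\cos(H,K;G)=\sup\norm{P_HP_K-P_G},$$
with the supremum over all representations of $G$. It is symmetric in $H$ and
$K$. It is also the least $\theta$ such that $\norm{P_Hv}\le\theta\norm{v}$
whenever $v$ is $K$-invariant and $P_Gv=0$.

If $A=\bigoplus_\alpha\End(V_\alpha)$ is a finite-dimensional $C^*$-algebra, we
write $\U(A)$ for its unitary group and $\SU(A)=\prod_\alpha\SU(V_\alpha)$.
Since $\SU(A)$ is the commutator subgroup of $\U(A)$, a unital inclusion
$A\subseteq A'$ gives an inclusion $\SU(A)\subseteq\SU(A')$. A unitary operator
on a subspace is extended by the identity on the orthogonal complement.

Distances in $\PSU(V)$ are measured in the operator norm, minimized over
phases, and distances in $\bG_n$ by the maximum over the factors. A random
unitary $g$ is a \emph{$k$-design with relative error $\eps$} if the map
$\rho\mapsto\E\,g^{\otimes k}\rho\,(g^*)^{\otimes k}$ lies between $1-\eps$ and
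$1+\eps$ times the same map for Haar measure, in the completely positive order.

\subsection{Quantum algebra}

Let $\cC$ be a unitary fusion category \cite{EGNO}, and let $Z$ be an object of
Frobenius--Perron dimension $d>1$. We write $Z^n=Z^{\otimes n}$, and we let
$S_n$ be the set of isomorphism classes of simple summands of $Z^n$. Then
$$A_n=\End(Z^n)=\bigoplus_{c\in S_n}\End(X(n,c)),\qquad X(n,c)=\Hom(c,Z^n).$$
Inside $A_n$, let
$$A[a,b]=1_{Z^a}\otimes A_{b-a}\otimes1_{Z^{n-b}},\qquad
G[a,b]=\SU(A[a,b]),\qquad P[a,b]=P_{G[a,b]}.$$

In the Jones case, $\cC$ is the reduced skein category of the Kauffman bracket.
It is unitary for a suitable choice of $t^{1/4}$ \cite{Tur}, and the choice
does not affect the projective representations. The simple objects are the
colors $0,1,\dots,r-2$, the object $Z$ is one strand, and $d=2\cos(\pi/r)$. The
dimension of $\Hom(c,x\otimes Z^k)$ is the number of walks from $x$ to $c$ with
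$k$ steps $\pm1$ that stay among these colors. The generator $\tau_i$ acts by a
unitary element of $A[i-1,i+1]$ with two eigenvalues, which are roots of unity
with ratio $-t$. The group $\bG_n$ is the quotient of $\U(A_n)$ by its center,
and $G[0,n]$ maps onto it. We normalize $J(L,t)$ to be $1$ on the unknot.

\section{The tools}
\label{s:tools}

In the first two lemmas, $G$ is a compact, connected Lie group with an
invariant inner product on its Lie algebra $\mg$. We write $p_\mh$ for the
orthogonal projection of $\mg$ onto a subalgebra $\mh$.

\begin{lemma}[Contraction; after Oliveira \cite{Oli}]
Let $H$ be a random closed subgroup of $G$ with Lie algebra $\mh$. If
$\E\,p_\mh\ge\lambda$, then $\norm{\E\,P_H-P_G}\le1-\lambda/2$ in every
representation.
\label{l:contract}
\end{lemma}

\lem{l:contract} reduces a question about all representations to one about the
adjoint representation. It is weak, because $\lambda$ is at most the expected
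value of $\dim H/\dim G$. For a local subgroup of $G[0,n]$, this ratio is
exponentially small. We will only apply the lemma to large subgroups, or inside
of a fixed group.

\begin{lemma}[Spanning]
If the Lie algebras of closed subgroups $H_1,\dots,H_m$ span $\mg$, then there
is a constant $C$ such that
$\norm{v-P_Gv}^2\le C\sum_i\norm{v-P_{H_i}v}^2$ in every representation. If the
Lie algebras of closed subgroups $H$ and $K$ generate $\mg$, then
$\cos(H,K;G)<1$.
\label{l:span}
\end{lemma}

\begin{lemma}[Weights]
Let $W=\bigoplus_x U_x\otimes F_x$ be a non-zero, finite-dimensional Hilbert
space, with $\dim F_x\ge q\ge5$ for every $x$. Let
$H=\prod_x\SU(F_x)\subseteq\SU(W)$. Then every non-trivial irreducible
representation $V$ of $\SU(W)$ satisfies
$$\dim V^H\le\frac3q\dim V.$$
\label{l:weights}
\end{lemma}

The point of \lem{l:weights} is that the spaces $U_x$ may be arbitrarily large.
It is used only for the next lemma.

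\begin{lemma}[Insertion]
Let $W$, $H$, and $q$ be as in \lem{l:weights}, and let $E$ and $V'$ be
finite-dimensional Hilbert spaces with $\dim E=e\ge1$. Let $G$ be a closed
subgroup of $\U((W\otimes E)\oplus V')$ that contains both $L=\SU(W\otimes E)$
and
$$\Delta=\{(g\otimes1)\oplus\sigma(g)\mid g\in\SU(W)\},$$
where $\sigma$ is some representation of $\SU(W)$ on $V'$. Let $R\subseteq G$
be a closed subgroup that contains $1_W\otimes\SU(E)$ and, for every unit
vector $\xi\in E$, the copy $H_\xi$ of $H$ in $\SU(W\otimes\xi)$. Then every
$\Delta$-invariant vector $v$ in a representation of $G$ satisfies
$$\norm{P_R(v-P_Lv)}\le\frac{7e^2}{\sqrt q}\norm{v}.$$
\label{l:insert}
\end{lemma}

Thus, when $q$ is large compared with $e^4$, an average over the large group
$L$ can be inserted between $P_R$ and $v$ at almost no cost, even though $R$
may be tiny compared with $L$. The group $L$ does not mix different summands of
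a direct sum. For that we will insert several such groups and use the following
lemma.

\begin{lemma}[Rows and columns]
For each $\alpha$ in a finite set, let
$V_\alpha=\bigoplus_{y,y'}V_{\alpha,y,y'}$ be a finite-dimensional Hilbert
space, with $\dim V_{\alpha,y,y'}\ge\max(3,\kappa\dim V_\alpha)$ for all $y$
and $y'$. Let
$$G=\prod_\alpha\SU(V_\alpha),\quad
L=\prod_{\alpha,y}\SU\Bigl(\bigoplus_{y'}V_{\alpha,y,y'}\Bigr),\quad
L'=\prod_{\alpha,y'}\SU\Bigl(\bigoplus_{y}V_{\alpha,y,y'}\Bigr).$$
Then $\cos(L,L';G)^2\le1-\kappa/2$.
\label{l:rows}
\end{lemma}

\begin{lemma}[Generation]
Let $N_0\subseteq N_1,N_2\subseteq M$ be unital inclusions of
finite-dimensional $C^*$-algebras. Suppose that each simple summand of $N_0$ is
a matrix algebra of size at least $3$, and that the products $n_2n_1$ with
$n_i\in N_i$ span $M$. Then $\cos(\SU(N_1),\SU(N_2);\SU(M))<1$.
\label{l:gen}
\end{lemma}

The next two lemmas are standard in the theory of spin chains. We include their
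short proofs in order to have the exact forms that we need.

\begin{lemma}[Martingale; Nachtergaele \cite{Nac}]
Let $Q_\ell\ge Q_{\ell+1}\ge\dots\ge Q_n$ and $R_\ell,\dots,R_n$ be orthogonal
projections with $R_\ell=Q_\ell$. For $m>\ell$, suppose that $R_m\ge Q_m$, that
$R_m$ commutes with $Q_i$ when $i\le m-\ell$, and that
$\norm{R_mQ_{m-1}-Q_m}\le\eps\le\ell^{-1/2}$. Then
$$\sum_{m=\ell}^n(1-R_m)\ge(1-\eps\sqrt\ell)^2(1-Q_n).$$
\label{l:mart}
\end{lemma}

\begin{lemma}[Detectability; after \cite{AALV,AAV}]
Let $0\le T_1,\dots,T_m\le1$ be operators, each of which commutes with all but
at most $p$ of the others. If $\sum_i(1-T_i)\ge\gamma$, then
$$\norm{T_m\cdots T_1}^2\le\bigl(1+\gamma/(p+1)^2\bigr)^{-1}.$$
\label{l:detect}
\end{lemma}

Finally, we use two deep theorems as black boxes. The first is needed only for
$\SU(2)$ and $\SU(3)$, and the second only for \thm{th:expander}.

\begin{theorem}[Bourgain--Gamburd \cite{BG1,BG2}]
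Suppose that $g_1,\dots,g_m\in\SU(N)$ have algebraic entries and generate a
dense subgroup. Then there is a constant $C$ such that
$\norm{v-P_{\SU(N)}v}^2\le C\sum_j\norm{g_jv-v}^2$ in every representation of
$\SU(N)$.
\label{th:bg}
\end{theorem}

\begin{theorem}[Kassabov \cite{Kas}]
There are constants $K_0$ and $C_0$, and generating sets of the symmetric
groups $\Sym(m)$ of size at most $K_0$, with the following property. In any
representation, a vector that is moved by at most $\delta$ by each generator is
moved by at most $C_0\delta$ by every permutation.
\label{th:kas}
\end{theorem}

\section{Proofs of the tools}
\label{s:toproofs}

\begin{proof}[Proof of \lem{l:contract}]
It is enough to treat a non-trivial irreducible representation. On it,
$$\norm{v}_1=\max\{\norm{Yv}\mid Y\in\mg,\ |Y|=1\}$$
is a $G$-invariant norm, so that $\norm{P_Hv}_1\le\norm{v}_1$. Since $\mh$
annihilates $P_Hv$,
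$$\norm{YP_Hv}=\norm{(Y-p_\mh Y)P_Hv}\le|Y-p_\mh Y|\,\norm{v}_1.$$
If $|Y|=1$, then $\E|Y-p_\mh Y|^2\le1-\lambda$. Hence
$\norm{\E\,P_Hv}_1\le\sqrt{1-\lambda}\,\norm{v}_1$. So every eigenvalue of the
positive operator $\E\,P_H$ is at most $\sqrt{1-\lambda}\le1-\lambda/2$.
\end{proof}

\begin{proof}[Proof of \lem{l:span}]
For the first claim, apply \lem{l:contract} to a subgroup chosen uniformly from
the $H_i$. The operator $\E\,p_\mh$ is positive definite.

For the second claim, consider the span of the Lie algebras of all conjugates
of $H$ and $K$ by words in $H\cup K$. It is closed under brackets with both Lie
algebras, so it is $\mg$. Choose finitely many conjugates that span. Let $v$ be
a $K$-invariant unit vector with $P_Gv=0$, and let $\delta=\norm{v-P_Hv}$. A
word $g$ of length $m$ moves $v$ by at most $2m\delta$. The vector $gv$ is
invariant under $gKg^{-1}$, and $gP_Hv$ is invariant under $gHg^{-1}$. The
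first claim then gives $1\le C'\delta^2$, with $C'$ independent of the
representation. Thus $\norm{P_Hv}^2=1-\delta^2\le1-1/C'$.
\end{proof}

\begin{proof}[Proof of \lem{l:weights}]
Let $w=\dim W$. Choose orthonormal bases of the $U_x$ and the $F_x$, and use
the resulting basis of $W$. Its $w$ positions fall into \emph{blocks}
$U_x\otimes f$, one for each basis vector $f$ of each $F_x$. Every block has at
most $w/q$ positions, and every $x$ has at least five blocks. A weight of
$\SU(W)$ is a vector in $\mathbb{Z}^w$ modulo constant vectors. Call it
\emph{balanced} if, for each $x$, it has the same sum on all of the blocks of
$x$. These are the weights that are trivial on the diagonal torus of $H$, so
$V^H$ lies in the sum of the balanced weight spaces.

First consider the zero weight. All $w(w-1)$ roots have the same multiplicity
$m$ in $V$. No non-zero vector of weight zero is killed by all $w-1$ simple
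raising operators, since $V$ is irreducible and non-trivial. So the zero weight
has multiplicity at most $(w-1)m\le(\dim V)/w\le(\dim V)/q$.

Weight multiplicities are invariant under permutations of the positions. It
therefore remains to show that, among the rearrangements of a non-constant
$\mu\in\mathbb{Z}^w$, the proportion $p$ of balanced ones is at most $2/q$. Fix
a most frequent value of $\mu$, and call the $s\ge1$ entries with other values
\emph{exceptional}. In any rearrangement, every entry differs from at least $s$
others, so there are at least $sw/2$ unordered pairs of positions with unequal
entries. Each such pair includes an exceptional entry. Hence at most $sw/q$ of
these pairs lie within a block, and at most $sw/q$ of them join two prescribed
blocks.

Join a balanced rearrangement $\nu$ to each $\nu'$ that is obtained from it by
exchanging two unequal entries in different blocks. The exchange alters exactly
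two block sums. Since every $x$ has at least five blocks, these two blocks can
be recognized from $\nu'$ alone: they are the ones whose sums differ from the
majority for their $x$. So $\nu'$ is unbalanced and has at most $sw/q$
neighbors, while $\nu$ has at least $sw/2-sw/q$ neighbors. Counting edges gives
$p(\frac12-\frac1q)\le(1-p)\frac1q$, which says that $p\le2/q$.
\end{proof}

\begin{proof}[Proof of \lem{l:insert}]
Let $L_\xi=\SU(W\otimes\xi)$. We claim that if $u$ is $\Delta$-invariant, then
\begin{equation}
\norm{P_{H_\xi}u-P_{L_\xi}u}\le\sqrt{3/q}\,\norm{u}.
\label{e:one}
\end{equation}
Each element of $\Delta$ is the product of its restriction to $W\otimes\xi$,
which lies in $L_\xi$, and its restriction to the orthogonal complement. This
defines a homomorphism $\SU(W)\times\SU(W)\to G$ that takes the first factor to
$L_\xi$ and the diagonal to $\Delta$. Decompose the representation into
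irreducibles for this product. By Schur's lemma, $u$ has non-zero components
only in summands of the form $V\otimes V^*=\End(V)$, and each such component is
a multiple of the identity. If $V$ is trivial, then both projections in
\eqref{e:one} fix the component. Otherwise $P_{L_\xi}$ kills it, while
$P_{H_\xi}$ multiplies its squared norm by $\dim V^H/\dim V$. So \eqref{e:one}
follows from \lem{l:weights}.

Now choose $\xi$ uniformly from the unit sphere, and let
$$T=\tfrac12P_{1\otimes\SU(E)}+\tfrac12\E\,P_{L_\xi}.$$
All of these subgroups are normalized by $\Delta$, so $T$ preserves
$\Delta$-invariance. Since $R$ contains $1\otimes\SU(E)$ and each $H_\xi$,
\begin{equation}
\norm{P_R(1-T)u}=\tfrac12\norm{\E\,P_R(P_{H_\xi}-P_{L_\xi})u}
\le\tfrac12\sqrt{3/q}\,\norm{u}
\label{e:two}
\end{equation}
for $\Delta$-invariant $u$.

Next we apply \lem{l:contract} to $L$, with the trace inner product. The Lie
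algebra of $L$ is the orthogonal sum of $1\otimes\su(E)$ and
$\su(W)\otimes\mathrm{Herm}(E)$, and the Lie algebra of $L_\xi$ is
$\su(W)\otimes\xi\xi^*$. For a Hermitian operator $h$ on $E$,
$$\E\braket{\xi,h\xi}^2=\frac{\Tr(h^2)+(\Tr\,h)^2}{e(e+1)}
\ge\frac{\Tr(h^2)}{2e^2}.$$
So we can take $\lambda=1/(4e^2)$, and $\norm{T-P_L}\le1-1/(8e^2)$.

The vector $u=v-P_Lv$ is $\Delta$-invariant, because $\Delta$ normalizes $L$.
It satisfies $u=\sum_{j\ge0}(1-T)T^ju$. Applying \eqref{e:two} to each $T^ju$
gives
$$\norm{P_Ru}\le\tfrac12\sqrt{3/q}\cdot8e^2\norm{u}
\le7e^2q^{-1/2}\norm{v}.\qedhere$$
\end{proof}

\begin{proof}[Proof of \lem{l:rows}]
Let $\ml$ and $\ml'$ be the Lie algebras of $L$ and $L'$, let $g\in L$ be Haar
random, and let $\Phi=\E\,p_{g\ml'g^{-1}}$, using the trace inner product. We
claim that $\Phi$ preserves $\ml^\perp$ and that $\Phi\ge\kappa$ there.
Everything is a direct sum over $\alpha$, so we can drop $\alpha$. Let
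$V_y=\bigoplus_{y'}V_{y,y'}$ be a row. As a representation of $L$,
$$\mg_\C=\ml_\C\oplus\mz\oplus\bigoplus_{x\ne y}\Hom(V_x,V_y),$$
where $\mz$ consists of the traceless operators that are scalar on each row.
The rows have dimension at least $3$. Hence no two of these summands share an
irreducible constituent, and each $\Hom(V_x,V_y)$ is irreducible. Since $\Phi$
commutes with $L$, it preserves each summand and is a scalar on
$\Hom(V_x,V_y)$. Taking the trace in a basis of matrix units, this scalar is
$$\sum_{y'}\frac{\dim V_{x,y'}}{\dim V_x}\cdot\frac{\dim V_{y,y'}}{\dim V_y}
\ge\kappa.$$
If $h\in\mz$ acts on $V_y$ by $h_y$, then
$\braket{h,\Phi h}=|p_{\ml'}h|^2$, and $p_{\ml'}$ subtracts from $h$ its mean
on each column. A single column $y'$ already contributes
$$\min_{z\in\C}\sum_y(\dim V_{y,y'})|h_y-z|^2
\ge\kappa\min_{z\in\C}\sum_y(\dim V_y)|h_y-z|^2=\kappa|h|^2.$$
This proves the claim.

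Thus $\frac12(p_\ml+\Phi)\ge\kappa/2$. By \lem{l:contract}, the operator
$T=\frac12(P_L+\E\,P_{gL'g^{-1}})$ satisfies $\norm{T-P_G}\le1-\kappa/4$. If
$v$ is an $L$-invariant unit vector with $P_Gv=0$, then
$\braket{v,Tv}=\frac12(1+\norm{P_{L'}v}^2)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of \lem{l:gen}]
By \lem{l:span} and complexification, it suffices to show that the Lie algebra
$\mh$ generated by $[N_1,N_1]$ and $[N_2,N_2]$ is $[M,M]$. Let $e_1,\dots,e_m$
be the diagonal matrix units of all of the summands of $N_0$, and let $i\ne j$.
If $x$ lies in $e_iN_1e_j$ or $e_iN_2e_j$, then $x=[e_i,x]\in\mh$.

The space $e_iMe_j$ is spanned by products $(e_in_2e_l)(e_ln_1e_j)$. Since the
summands of $N_0$ have size at least $3$, we can write $e_l=u^*e_{l'}u$ with
$u\in N_0$ and $l'\ne i,j$. After absorbing $u^*$ into $n_2$ and $u$ into
$n_1$, we may assume that $l\ne i,j$. Then both factors lie in $\mh$, and their
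product equals their commutator. So $e_iMe_j\subseteq\mh$ for all $i\ne j$.

In each simple summand $\End(V)$ of $M$, the decomposition $V=\bigoplus_ie_iV$
has at least three non-zero terms. We have shown that $\mh$ contains its
off-diagonal blocks, and these generate $\mathfrak{sl}(V)$.
\end{proof}

\begin{proof}[Proof of \lem{l:mart}]
Let $E_\ell=1-Q_\ell$, and let $E_m=Q_{m-1}-Q_m$ for $m>\ell$. These are
mutually orthogonal projections with sum $1-Q_n$, and $\norm{R_mE_m}\le\eps$.
The projection $R_m$ commutes with $E_i$ unless $m-\ell<i\le m$. Let $F_m$ be
the sum of the $E_i$ in this range. Both sides of the desired inequality vanish
on the image of $Q_n$, so let $Q_nv=0$. Then
\begin{align*}
\norm{E_mv}^2&=\braket{(1-R_m)v,E_mv}+\braket{F_mv,R_mE_mv}\\
&\le\bigl(\norm{(1-R_m)v}+\eps\norm{F_mv}\bigr)\norm{E_mv}.
\end{align*}
Divide by $\norm{E_mv}$ when it is non-zero, and take the Euclidean norm over
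$m$. Since $\sum_m\norm{F_mv}^2\le\ell\norm{v}^2$, we obtain
$$\norm{v}\le\Bigl(\sum_m\norm{(1-R_m)v}^2\Bigr)^{1/2}
+\eps\sqrt\ell\,\norm{v}.\qedhere$$
\end{proof}

\begin{proof}[Proof of \lem{l:detect}]
Given $v_0$, let $v_i=T_iv_{i-1}$ and
$\delta_i^2=\norm{v_{i-1}}^2-\norm{v_i}^2$, and let $D_i=(1-T_i)^{1/2}$. From
$(1-T_i)^2\le1-T_i\le1-T_i^2$, we get $\norm{v_i-v_{i-1}}\le\delta_i$ and
$\norm{D_iv_i}\le\norm{D_iv_{i-1}}\le\delta_i$. In passing from $v_{j-1}$ to
$v_j$, the norm of $D_iv_{j-1}$ does not increase if $T_j$ commutes with $T_i$,
and otherwise it increases by at most $\delta_j$. So $\norm{D_iv_m}$ is at most
a sum of $p+1$ of the $\delta_j$, and each $\delta_j$ is used for at most $p+1$
values of $i$. Therefore
$$\gamma\norm{v_m}^2\le\sum_i\norm{D_iv_m}^2\le(p+1)^2\sum_j\delta_j^2
=(p+1)^2\bigl(\norm{v_0}^2-\norm{v_m}^2\bigr).\qedhere$$
\end{proof}

\section{Quantum algebra}
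\label{s:quantum}

The summands of the powers of $Z$ generate a fusion subcategory of $\cC$; in
particular they are closed under duals \cite[\S4.11]{EGNO}. We may assume that
this subcategory is all of $\cC$. Each statement below has a \emph{mirror
image}, obtained by reversing the tensor product.

By semisimplicity, for any object $Y$ there is a unitary splitting
\begin{equation}
\Hom(c,Z^a\otimes Y)\cong\bigoplus_{x\in S_a}X(a,x)\otimes\Hom(c,x\otimes Y),
\label{e:split}
\end{equation}
in which $A_a$ acts on the first factors. Using it and its mirror image, we can
identify three enlargements of $A[a,b]$ in $A_n$. With a prime denoting the
commutant, they are
\begin{align*}
A^-[a,b]&=A[0,a]'\cap A[0,b]
\cong\bigoplus_{x\in S_a}\End(x\otimes Z^{b-a}),\\
A^+[a,b]&=A[b,n]'\cap A[a,n]
\cong\bigoplus_{y\in S_{n-b}}\End(Z^{b-a}\otimes y),\\
A^\pm[a,b]&=A[0,a]'\cap A[b,n]'\cap A_n
\cong\bigoplus_{x\in S_a,\ y\in S_{n-b}}\End(x\otimes Z^{b-a}\otimes y).
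\end{align*}
The inclusions among them are given by tensoring with identity morphisms. Their
elements have access to the total charge to the left of the interval, or to the
right, or both, so they are not local. We denote their special unitary groups
by $G^-[a,b]$, $G^+[a,b]$, and $G^\pm[a,b]$.

\begin{lemma}
There are constants $k_0\ge1$ and $\kappa>0$, with $\kappa d^{k_0}\ge5$, such
that the following statements and their mirror images hold whenever $k\ge k_0$
and $x\in S_m$.
\begin{enumerate}
\item If $c\in S_{m+k}$, then
$\kappa d^k\le\dim\Hom(c,x\otimes Z^k)\le\kappa^{-1}d^k$.
\item If $y$ is simple, then $\End(x\otimes Z^k\otimes y)$ is spanned by the
products $(1_x\otimes g)(f\otimes1_y)$ with $f\in\End(x\otimes Z^k)$ and
$g\in\End(Z^k\otimes y)$.
\end{enumerate}
\label{l:fusion}
\end{lemma}

\begin{proof}
The matrix of right multiplication by $Z$ on the simple objects is non-negative
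and irreducible, with Perron--Frobenius eigenvalue $d$. Let $p$ be its period,
and let $\Omega_i$, for $i\in\mathbb{Z}/p$, be its cyclic classes, with the
unit object in $\Omega_0$. Then $S_m\subseteq\Omega_m$, with equality for large
$m$. By the Perron--Frobenius theorem, the entries of the $k$th power of the
matrix that lead from $\Omega_m$ to $\Omega_{m+k}$ are comparable to $d^k$ when
$k$ is large. This is case 1.

For case 2, we first check that every simple summand $z$ of
$x^*\otimes x\otimes Z^k$ occurs in $Z^k$. We have $z\in S_j$ for some $j$. By
duality, $x\otimes z$ and $x\otimes Z^k$ share a simple summand, which then
lies in both $S_{m+j}$ and $S_{m+k}$. So $j\equiv k$ modulo $p$, and
$z\in\Omega_k=S_k$.

Now bend the outgoing strand $x$ and the incoming strand $y$ to get an
isomorphism
$$\End(x\otimes Z^k\otimes y)\cong
\Hom(x^*\otimes x\otimes Z^k,\ Z^k\otimes y\otimes y^*).$$
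The products in the statement correspond exactly to the morphisms that factor
through $Z^k$. These span, by semisimplicity and the previous paragraph.
\end{proof}

In the Jones case we also need the denseness theorem.

\begin{theorem}[Freedman--Larsen--Wang \cite{FLW}; Kuperberg \cite{Kup}]
If $n\ge5$, then $B_n$ is dense in $\bG_n$. If $r\ne10$, then $B_3$ is dense in
$\PSU(X(3,1))$. If $r=10$, then $B_4$ is dense in $\PSU(X(4,2))$ and has finite
image in $\PSU(X(4,0))$.
\label{th:dense}
\end{theorem}

\section{Proof of the main results}
\label{s:mproofs}

In this section, $C$ and $\theta<1$ denote positive constants that depend only
on $Z$ and may change from line to line. We first show how to add one more
object to a long chain, if the local group is allowed to read the total charge
beyond its far end.

\begin{lemma}
Let $\cY$ be a non-empty set of pairwise non-isomorphic objects, each of which
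is simple or equal to $Z$. Let $0\le k\le n$, and let
$$M=\bigoplus_{Y\in\cY}\End(Z^n\otimes Y),$$
which contains $A_{n-k}\subseteq A_n$ diagonally. Let $R=\SU(A_{n-k}'\cap M)$.
Then
$$\cos(R,\SU(A_n);\SU(M))\le C\theta^k.$$
The mirror image statement also holds.
\label{l:read}
\end{lemma}

\begin{proof}
We may assume that $k\ge20k_0$. Write $M=\bigoplus_\alpha\End(V_\alpha)$, where
$\alpha=(Y,c)$ ranges over the boundedly many pairs with
$V_\alpha=\Hom(c,Z^n\otimes Y)\ne0$. For $k_0\le u\le k/10$, cut the chain $u$
strands before its end. By \eqref{e:split},
$$V_\alpha=\bigoplus_{y\in S_{n-u}}W_y\otimes E_{y,\alpha},\qquad
W_y=X(n-u,y),\qquad E_{y,\alpha}=\Hom(c,y\otimes Z^u\otimes Y).$$
Since $E_{y,\alpha}$ is the sum over $c'\in S_n$ of
$\Hom(c',y\otimes Z^u)\otimes\Hom(c,c'\otimes Y)$, and since $V_\alpha\ne0$,
\lem{l:fusion} gives $\kappa d^u\le\dim E_{y,\alpha}\le Cd^u$. Define
$$K_u=\SU(A_{n-u})=\prod_y\SU(W_y)\quad\subseteq\quad
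L_u=\prod_{y,\alpha}\SU(W_y\otimes E_{y,\alpha}).$$

We claim that every $K_u$-invariant vector $v$ satisfies
\begin{equation}
\norm{P_R(v-P_{L_u}v)}\le Cd^{-k/4}\norm{v}.
\label{e:cut}
\end{equation}
Fix $y$ and $\alpha$, and split again:
$$W_y=\bigoplus_{x\in S_{n-k}}U_x\otimes F_x,\qquad U_x=X(n-k,x),\qquad
F_x=\Hom(y,x\otimes Z^{k-u}).$$
Here $\dim F_x\ge q=\kappa d^{9k/10}\ge5$. The group $R$ is the product of the
special unitary groups of the multiplicity spaces of the $U_x$ in the various
$V_\alpha$, and $F_x\otimes E_{y,\alpha}$ is a subspace of such a multiplicity
space. So $R$ contains $1_{W_y}\otimes\SU(E_{y,\alpha})$ and all of the groups
$H_\xi$ of \lem{l:insert}. We apply that lemma with $G=\SU(M)$, with
$L=\SU(W_y\otimes E_{y,\alpha})$, and with $\Delta$ the factor $\SU(W_y)$ of
$K_u$. It lets us replace $v$ by $P_Lv$ behind $P_R$, with an error of at most
$Cd^{k/5-9k/20}\norm{v}=Cd^{-k/4}\norm{v}$. The new vector is still
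$K_u$-invariant, because $K_u$ normalizes $L$. Doing this for each of the
boundedly many pairs $(y,\alpha)$ proves \eqref{e:cut}.

Next let $u'=u+k_0\le k/10$. The two cuts together decompose $V_\alpha$ into
the pieces
$$X(n-u',y')\otimes\Hom(y,y'\otimes Z^{k_0})\otimes E_{y,\alpha},\qquad
y\in S_{n-u},\quad y'\in S_{n-u'}.$$
By \lem{l:fusion}, each piece has dimension at least $\max(5,\kappa^3d^n)$,
while $\dim V_\alpha\le Cd^n$. So \lem{l:rows} gives
\begin{equation}
\cos(L_u,L_{u'};\SU(M))\le\theta_0
\label{e:cuts}
\end{equation}
for a constant $\theta_0<1$.

Now let $v_0$ be an $\SU(A_n)$-invariant unit vector with $P_{\SU(M)}v_0=0$.
Let $j=\lfloor k/(10k_0)\rfloor$, and let $v_i=P_{L_{ik_0}}v_{i-1}$ for
$1\le i\le j$. The vector $v_{i-1}$ is invariant under $K_{ik_0}$, since this
group lies in $\SU(A_n)$ when $i=1$ and in $L_{(i-1)k_0}$ when $i>1$. So
\eqref{e:cut} bounds each $P_R(v_{i-1}-v_i)$, and \eqref{e:cuts} gives
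$\norm{v_j}\le\theta_0^{j-1}$. Altogether,
$$\norm{P_Rv_0}\le Cjd^{-k/4}+\theta_0^{j-1}\le C\theta^k.\qedhere$$
\end{proof}

We must still pass from $G^-[a,n]$ to the local group $G[a,n]$. The next lemma
says that the difference between them is detected, with constant strength, by
a short interval at the left end.

\begin{lemma}
There are constants $k_1$ and $\theta_1<1$ such that, if $0\le a$ and
$b=a+k_1\le n$, then
$$\cos(G^-[a,b],G[a,n];G^-[a,n])\le\theta_1.$$
\label{l:test}
\end{lemma}

\begin{proof}
Apply the mirror image of \lem{l:read}, with $\cY=S_a$, to the chain of $n-a$
strands. Its algebra $M$ is $A^-[a,n]$, and its group $R$ is $G^\pm[a,b]$. So
we can fix $k_1\ge k_0$ such that
$$\cos(R,G[a,n];G^-[a,n])\le\tfrac12.$$
By \lem{l:fusion}, the algebras
$A[a,b]\subseteq A^-[a,b],A^+[a,b]\subseteq A^\pm[a,b]$ satisfy the hypotheses
of \lem{l:gen}. Up to isomorphism, this square of algebras depends only on the
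sets $S_a$ and $S_{n-b}$, for which there are finitely many possibilities.
Hence
$$\cos(G^-[a,b],G^+[a,b];R)\le\theta_2$$
for a constant $\theta_2<1$.

Let $v$ be a $G[a,n]$-invariant unit vector that is orthogonal to the
invariants of $G^-[a,n]$, so that $\norm{P_Rv}\le\frac12$. The group $G^+[a,b]$
lies in both $G[a,n]$ and $R$, so it fixes $v-P_Rv$. Therefore
\begin{align*}
\norm{P_{G^-[a,b]}v}^2&=\norm{P_Rv}^2+\norm{P_{G^-[a,b]}(v-P_Rv)}^2\\
&\le\norm{P_Rv}^2+\theta_2^2\bigl(1-\norm{P_Rv}^2\bigr)
\le\tfrac14+\tfrac34\theta_2^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of \thm{th:glue}]
We first prove that, for $1\le\ell\le n$,
\begin{equation}
\cos(G[0,n-1],G[n-\ell,n];G[0,n])\le C\theta^\ell.
\label{e:step}
\end{equation}
The idea is that the overlap has room for many disjoint copies of the test in
\lem{l:test}, and all of them lie in $G[0,n-1]$. We may assume that
$\ell\ge2k_1$. Let $j=\lfloor\ell/(2k_1)\rfloor$ and $a_i=n-\ell+ik_1$, so that
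$a_j\le n-\ell/2$. Let
$$H_i=G[a_i,n],\qquad G_i=G^-[a_i,n]\qquad(0\le i\le j),$$
and let $N_i=G^-[a_i,a_{i+1}]$ for $0\le i<j$. The groups $H_i$ and $G_i$
decrease with $i$, and $G_i$ contains $H_i$ and $N_i$. Also
$N_i\subseteq G[0,a_{i+1}]$, so $N_i$ commutes with $H_{i+1}$ and lies in
$G[0,n-1]$.

Let $v_0$ be an $H_0$-invariant unit vector with $P[0,n]v_0=0$, and let
$v_{i+1}=P_{N_i}v_i$. By induction, $v_i$ is $H_i$-invariant, and hence so is
$w_i=v_i-P_{G_i}v_i$. In the decomposition
$$v_{i+1}=P_{G_i}v_i+P_{N_i}w_i,$$
the first term is $G_{i+1}$-invariant. So
$\norm{w_{i+1}}\le\norm{P_{N_i}w_i}\le\theta_1\norm{w_i}$ by \lem{l:test}, and
$\norm{w_j}\le\theta_1^j$. Moreover,
$$P[0,n-1]v_0=P[0,n-1]v_j=P[0,n-1]P_{G_j}v_j+P[0,n-1]w_j.$$
To bound the first term, apply \lem{l:read} with $n-1$ in place of $n$, with
$\cY=\{Z\}$, and with $k=n-1-a_j\ge\ell/2-1$. Then $M=A_n$ and $R=G_j$, so the
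term has norm at most $C\theta^k$. This proves \eqref{e:step}.

For case 1 of the theorem, let $b<m\le n$. Since $P[a,n]=P[a,n]P[a,m]$,
equation \eqref{e:step} with $m$ in place of $n$ gives
$$\norm{P[a,n](P[0,m-1]-P[0,m])}\le\norm{P[a,m]P[0,m-1]-P[0,m]}
\le C\theta^{m-a}.$$
Summing over $m$ gives the claim.

For case 2, apply \lem{l:mart} with $Q_m=P[0,m]$ and $R_m=P[m-\ell,m]$. Groups
on disjoint intervals commute, and \eqref{e:step} lets us take
$\eps=C\theta^\ell$. If $\ell$ is large, then $\eps\sqrt\ell\le\frac14$, and
$(1-\eps\sqrt\ell)^2\ge\frac12$.
\end{proof}

We now return to the Jones case. It remains to compare braids with Haar measure
on a fixed number of strands.

\begin{lemma}
For each $\ell\ge5$ there is a constant $C_\ell$ such that, in every
representation of $\U(A_\ell)$,
$$\norm{v-P_{\SU(A_\ell)}v}^2\le C_\ell\sum_{i=1}^{\ell-1}\norm{\tau_iv-v}^2.$$
\label{l:local}
\end{lemma}

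\begin{proof}
Let $s=3$ if $r\ne10$, and $s=4$ if $r=10$. Let $H=\SU(X(s,s-2))$, regarded as
a factor of $\SU(A_s)\subseteq\SU(A_\ell)$. By \thm{th:dense}, the projective
image of $B_s$ is dense for the color $s-2$ and finite for the other colors.
The determinants of the generators are roots of unity. So $B_s$ has a subgroup
of finite index whose image in $\U(A_s)$ is a dense subgroup of $H$. This
subgroup is finitely generated, and its matrices have algebraic entries in a
suitable orthonormal basis.

Let $\delta^2=\sum_i\norm{\tau_iv-v}^2$. Each fixed braid moves $v$ by
$O(\delta)$, so \thm{th:bg} gives $\norm{v-P_Hv}=O(\delta)$. For each fixed
$b\in B_\ell$, the vector $v$ is then within $O(\delta)$ of $bP_Hv$, which is
invariant under $bHb^{-1}$.

By \thm{th:dense}, the span of the Lie algebras of the groups $bHb^{-1}$ is an
ideal in $\bigoplus_c\su(X(\ell,c))$. If $\dim X(\ell,c)\ge2$, then
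$c\le\ell-2$. In this case there is a walk from $s-2$ to $c$ with $\ell-s$
steps, so that $H$ acts non-trivially on $X(\ell,c)$ by \eqref{e:split}. Hence
the ideal is the whole Lie algebra. Finitely many of the conjugates then span
it, and \lem{l:span} completes the proof.
\end{proof}

\begin{proof}[Proof of \thm{th:gap}]
Fix $\ell=\max(\ell_0,5)$, with $\ell_0$ from \thm{th:glue}. Pull the
representation back to $\U(A_n)$; then $P[0,n]=0$. If $n<\ell$, the theorem is
\lem{l:local}. Otherwise, \thm{th:glue} and \lem{l:local} give
$$\norm{v}^2\le2\sum_{a=0}^{n-\ell}\norm{v-P[a,a+\ell]v}^2
\le2C_\ell\sum_{a=0}^{n-\ell}\ \sum_{a<i<a+\ell}\norm{\tau_iv-v}^2
\le2\ell C_\ell\sum_{i=1}^{n-1}\norm{\tau_iv-v}^2.\qedhere$$
\end{proof}

\begin{remark}
This last deduction uses nothing about the Jones representations other than
\lem{l:local}. So in any unitary braided fusion category, the inequality of
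\lem{l:local} for a single $\ell\ge\ell_0$ implies the inequality of
\thm{th:gap} for all $n\ge\ell$. On the other hand, our proof depends on having
finitely many simple objects. For gates with a continuous $\SU(2)$ symmetry,
which correspond to $t=1$, the gap is diffusive and tends to zero \cite{LZ}.
\end{remark}

\section{Other results}
\label{s:other}

\begin{proof}[Proof of \cor{c:random}]
For case 1, we may assume that $\pi$ has no invariant vectors. The operator
$T_i=\frac14(2+\tau_i+\tau_i^{-1})$ satisfies $0\le T_i\le1$ and
$\braket{v,(1-T_i)v}=\frac14\norm{\tau_iv-v}^2$. So $\sum_i(1-T_i)\ge\gamma/4$
by \thm{th:gap}. The expectation of a sweep is the product of all of the $T_i$
in some order. By \lem{l:detect} with $p=2$, its norm is at most
$(1+\gamma/36)^{-1/2}$. We define $e^{-\eta}$ to be this number. Since
$\gamma\le4$, we have $\eta<1$.

In the other cases, let $N=\dim X(n,c)\le2^n$, and let $\pi_k$ be the
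representation $g\mapsto g^{\otimes k}\otimes\bar g^{\otimes k}$ of
$\PSU(X(n,c))$. By \cite[Lemma 4]{BHH}, the relative error of a $k$-design is
at most $N^{2k}$ times the operator norm in case 1 for $\pi=\pi_k$. This gives
case 2.

For case 3, we use the argument of Harrow, Recht, and Chuang \cite{HRC}. The
algebra $A_n$ has real dimension $2D_n$. By comparing volumes in its operator
norm, $\bG_n$ is covered by at most $(6/\eps)^{2D_n}$ balls of radius $\eps/2$.
So the ball $\Omega$ of this radius around the identity has Haar measure
$\mu\ge(\eps/6)^{2D_n}$. For any $g\in\bG_n$, case 1 for the regular
representation shows that the expected measure of $\beta_m\Omega\cap g\Omega$
is at least $\mu^2-e^{-\eta m}\mu$. This is positive for some
$m=O(D_n\log(1/\eps))$, and then some value of $\beta_m$ is within $\eps$ of
$g$.

For unit vectors $\phi,\psi\in X(n,c)$, the function
$|\braket{\phi,g\psi}|^{2k}$ is a matrix coefficient of $\pi_k$ between unit
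vectors. Its Haar average is $\binom{N+k-1}{k}^{-1}$, so
\begin{equation}
\biggl|\,\E|\braket{\phi,\beta_m\psi}|^{2k}-\binom{N+k-1}{k}^{-1}\biggr|
\le e^{-\eta m}.
\label{e:moment}
\end{equation}
In case 4, take $k=\lfloor\eta m\rfloor\le N/3$. The moment in \eqref{e:moment}
is then at most $(k/N)^k+e^{-k}\le2e^{-k}$. If the action of a given braid $b$
is within $\frac12$ of that of $\beta_m$, then
$|\braket{b\psi,\beta_m\psi}|^2\ge\frac12$. By Markov's inequality, this has
probability at most $2(2/e)^k$. There are at most $(2n)^j$ braids with at most
$j$ crossings, and a union bound gives case 4.

In case 5, take $c=0$, and let $\psi$ be the unit vector proportional to $n/2$
cups. Then
$$|J(L,t)|^2=d^{\,n-2}|\braket{\psi,\beta_m\psi}|^2.$$
For fixed $k$ we have $N^ke^{-\eta m}\to0$. So by \eqref{e:moment}, the $k$th
moment of $N|\braket{\psi,\beta_m\psi}|^2$ tends to $k!$, and this variable
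tends to the exponential law with mean $1$. Finally, diagonalizing the
adjacency matrix of the path of colors gives
$$N=\frac2r\sum_{j=1}^{r-1}\sin^2\Bigl(\frac{j\pi}r\Bigr)
\Bigl(2\cos\frac{j\pi}r\Bigr)^n\sim\frac4r\sin^2\Bigl(\frac\pi r\Bigr)d^{\,n}.$$
Hence $d^{\,n-2}/N\to r/(4\sin^2(2\pi/r))$.
\end{proof}

The last proof reduces the number of generators with a semidirect product, in
the manner of Alon, Lubotzky, and Wigderson \cite{ALW}.

\begin{proof}[Proof of \thm{th:expander}]
Divide the Artin generators into an odd \emph{layer} and an even layer.
Consider one of them, and rename its elements $\sigma_1,\dots,\sigma_m$, where
$m\ge2$. They commute and involve disjoint pairs of strands. For
$I\subseteq\{1,\dots,m\}$, let $\sigma_I=\prod_{i\in I}\sigma_i$. Treating each
pair of strands as a cable gives a homomorphism $B_m\to B_n$, and conjugation
by a cabled braid permutes the $\sigma_i$ by its underlying permutation.

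Let $h=\lfloor m/2\rfloor$. For each of the two layers, we put the following
braids in $\Sigma_n$: the generator $\sigma_1$, the product
$\sigma_{\{1,\dots,h\}}$, and one cabled lift of each of the generators of
$\Sym(m)$ in \thm{th:kas}. We also put in $\tau_1\tau_2\cdots\tau_{n-1}$, which
together with $\tau_1$ generates $B_n$. Thus $|\Sigma_n|\le2K_0+5$.

Suppose that every element of $\Sigma_n$ moves a unit vector $v$ by at most
$\delta$. Fix a layer. Each $\sigma_i^{2r}$ is trivial in $\bG_n$, so $v$ is an
orthogonal sum of joint eigenvectors $v_\chi$, where
$\chi=(\chi_1,\dots,\chi_m)$ ranges over tuples of $2r$th roots of unity. The
function $f(\chi)=\norm{v_\chi}$ is a unit vector in the permutation
representation of $\Sym(m)$ on these tuples. A cabled braid permutes the
eigenspaces, so each generator of $\Sym(m)$ moves $f$ by at most $\delta$. By
\thm{th:kas}, every permutation moves $f$ by at most $C_0\delta$.

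Write $\chi_I=\prod_{i\in I}\chi_i$. Then
\begin{equation}
\norm{\sigma_Iv-v}^2=\sum_\chi|\chi_I-1|^2f(\chi)^2.
\label{e:char}
\end{equation}
Every set $I$ of size $h$ is a permutation of $\{1,\dots,h\}$. So the triangle
inequality gives $\norm{\sigma_Iv-v}\le(1+2C_0)\delta$ for all such $I$.

If $\chi$ is constant and non-trivial, then $\chi_1\ne1$. If $\chi$ is not
constant, choose $i$ and $j$ with $\chi_i\ne\chi_j$. A uniformly random set $I$
of size $h$ contains exactly one of $i$ and $j$ with probability at least
$\frac12$, and exchanging them changes $\chi_I$. So $\chi_I\ne1$ with
probability at least $\frac14$. A $2r$th root of unity other than $1$ is at
distance at least $2/r$ from $1$. Averaging \eqref{e:char} over $I$, and adding
the same equation for $\sigma_1$, we obtain
$$r^{-2}\sum_{\chi\ne1}f(\chi)^2\le(1+2C_0)^2\delta^2+\delta^2.$$
Thus $v$ is within $O(r\delta)$ of a vector that is fixed by the whole layer.

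This holds for both layers, so every value of a sweep moves $v$ by
$O(r\delta)$. By case 1 of \cor{c:random}, the expectation of a sweep moves $v$
by at least $1-e^{-\eta}$. Hence $\delta$ is bounded below by a positive
constant that depends only on $r$.
\end{proof}

\end{document}
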